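\documentclass[prx,twocolumn,amssymb]{revtex4-2}
\usepackage{amsmath}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\lAngle}{\langle\hspace{-2pt}\langle}
\newcommand{\rAngle}{\rangle\hspace{-2pt}\rangle}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\epf}{\hfill$\square$}

\begin{document}

\title{Exponentially Long Quantum Memory in Monitored Symmetric Circuits at Finite Local Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The emergent gauge theory of a symmetric random circuit predicts that a $\mathbb{Z}_N$ charge survives weak measurements for a time exponential in the system size $L$. This description is controlled only when the local dimension is sent to infinity before $L$ and the circuit depth. We prove the prediction at fixed local dimension, down to qubits, and extend it to every finite symmetry group. Below a measurement strength that is independent of $L$ and of the local dimension, states that agree on every small fraction of the chain cannot be distinguished for a time $e^{cL}$, even by an observer who knows all gates and outcomes. For $\mathbb{Z}_N$ circuits, the coherent information of the logical qudit therefore stays exponentially close to $\log N$. The sharpening time is $e^{\Theta(L)}$ under weak measurements and $\mathcal{O}(\log L)$ under strong ones. We also prove that a maximally mixed state keeps an extensive entropy for exponential time, and that trajectories obey a volume law. For the trivial group, this establishes the volume-law phase of the monitored Haar-random qubit circuit. The proof is a contour expansion of the Born probabilities and requires no replica limit.
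\end{abstract}

\maketitle

\section{Introduction}

Local measurements compete with scrambling in monitored quantum circuits, and the competition produces a measurement-induced phase transition~\cite{LCF,SRN}. When measurements are weak, trajectories are expected to have volume-law entanglement. The same phase can be described as one in which mixed states purify exponentially slowly~\cite{GH}, or as a dynamically generated error-correcting code~\cite{CBQA}.

A global symmetry adds the question of how quickly the measurements reveal the total charge. The associated sharpening time $t_\#$ has been studied for $U(1)$~\cite{Agrawal,Barratt} and $SU(2)$~\cite{Majidy,MaVasseur} circuits. Vijay and Lee~\cite{VL} related it to a gauge theory in one higher dimension. They showed that the coherent information of a $\mathbb{Z}_N$ circuit equals that of a surface code when the multiplicity $n$ of each local charge tends to infinity. Expansions and simulations of the corresponding clock model then give a fuzzy phase with $t_\#\sim e^L$, a sharp phase, and an intermediate Coulomb phase for $N>4$. Later work has examined this clock model further~\cite{VL2,MT} and has studied learning in non-Abelian quantum doubles~\cite{EH}.

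The limit in Ref.~\cite{VL} is taken at fixed size $L$ and depth $t$. It does not determine whether a circuit with a given $n$ has a fuzzy phase. The order of limits matters: we show below that for unrecorded dephasing the equality of coherent informations fails at every finite $n$, after a time linear in $L$. The same difficulty arises without symmetry. There, the evidence for a volume-law phase at finite local dimension comes from numerics, replica calculations~\cite{BCA,JYVL,Vasseur} and spatially nonlocal models~\cite{FHH,Magni}. Rigorous results cover related questions, including a complexity transition~\cite{Suzuki} and measurement-induced entanglement in two-dimensional circuits and tensor networks of sufficiently large constant depth or bond dimension~\cite{MHM}. We know of no earlier proof of the volume-law or exponentially fuzzy phase in a brickwork circuit of qubits.

Here we prove that both phases exist. Our main result bounds the information in an exponentially long measurement record by the information available on a small fraction of the initial chain. It holds for every finite group, with constants independent of $n$. It implies that the logical qudit of Ref.~\cite{VL} is protected for exponential time at every $n\geq1$, that non-Abelian charges remain fuzzy for as long, and that the chain retains an extensive entropy. A variant of the argument gives the volume law.

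Our starting point is a method of McGinley, Ho and Malz~\cite{MHM}. They split local operations into a depolarizing part and a remainder, group the terms by domain walls, and bound each group by a second moment. Their walls need a large tension on the lattice scale, which two-qubit gates do not provide. We instead place the walls on a coarse spacetime grid. The main new estimate shows that a coarse wall segment has exponentially small weight, whatever measurements are made around it. The estimate uses only a spectral gap, and this is what allows an arbitrary finite symmetry.

\section{Symmetric circuits at finite multiplicity}

\subsection{Gates and Measurements}

Let $G$ be a finite group. We consider a ring with an even number $L$ of sites, each carrying the representation
\begin{align}
\mathcal{H}=\bigoplus_j n\mathcal{R}_j,\qquad q=\dim\mathcal{H},
\end{align}
where $j$ runs over all irreps. We write $V(g)$ for the group action on one site. We allow every $n\geq2$, and also $n=1$ when $G$ is Abelian and nontrivial. Thus $G=\mathbb{Z}_2$ with $n=1$ describes parity-conserving qubits, and trivial $G$ with $n=2$ is the usual qubit circuit.

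A time step consists of one brickwork layer of gates followed by a measurement of every site. The gates are independent and Haar distributed among the two-site unitaries commuting with $V(g)^{\otimes2}$. The measurement has Hermitian Kraus operators $K_s$, and we put $\cM_s(\rho)=K_s\rho K_s$. We say that it has strength at most $\epsilon$ if
\begin{align}\label{eq:strength}
\sum_s\pi_s\,\big\|\pi_s^{-1}\cM_s-\id\big\|_\diamond^2\leq\epsilon^2
\end{align}
for some probabilities $\pi_s>0$.

Two examples will be useful. The first is the $\mathbb{Z}_N$ clock measurement of Ref.~\cite{VL},
\begin{align}\label{eq:clock}
K_s=\sum_j\sqrt{p_{j-s}}\;\Pi_j,\qquad p_k\propto e^{\cos(2\pi k/N)/T},
\end{align}
where $\Pi_j$ projects onto charge $j$. Taking $\pi_s=1/N$ gives $\epsilon=e^{2/T}-1$. The second is a projective measurement with $r$ outcomes, performed with probability $p$. Taking $\pi_s=p/r$ for these outcomes, and $1-p$ for no measurement, gives $\epsilon=(r+1)\sqrt p$.

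\subsection{Information in the Measurement Record}

Let $\mathcal{N}_\bs$ be the unnormalized evolution for a record $\bs$ of $t$ time steps. We denote the Born average by $\lAngle\cdots\rAngle$ and the subsequent gate average by an overline. For an operator $O$ on the chain, define
\begin{align}
\Delta_t(O)=\overline{\sum_\bs\big|\Tr\mathcal{N}_\bs(O)\big|}.
\end{align}
For $O=\rho-\rho'$, this is the mean $\ell^1$ distance between the two record distributions. The absolute value is inside the gate average, so the observer knows the gates. Note that $\Delta_t(O)\leq\|O\|_1$ and that $\Delta_t$ is nondecreasing in $t$.

\begin{theorem}\label{thm:main}
For every $G$ and $0<\theta\leq1$ there are $\epsilon_0,c,L_0>0$, independent of $n$, with the following property. If $\epsilon\leq\epsilon_0$, $L\geq L_0$ and $t\leq e^{cL}$, then every operator $O$ obeys
\begin{align}\label{eq:main}
\Delta_t(O)\leq e^{-cL}\|O\|_1+e^{\theta L}\max_{|A|\leq\theta L}\|\Tr_{A^c}O\|_1,
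\end{align}
where the maximum is over sets of sites $A$.
\end{theorem}

\begin{theorem}\label{thm:volume}
For every $G$ there are $\epsilon_0,c,A_0>0$, independent of $n$, with the following property. Let $\epsilon\leq\epsilon_0$ and let $A$ be an interval with $A_0\leq|A|\leq L/2$. For every initial state and every $t\geq|A|$, the conditional state $\rho_{A|\bs}$ of the interval obeys
\begin{align}\label{eq:volume}
\overline{\lAngle(\Tr\rho_{A|\bs}^2)^{1/2}\rAngle}\leq e^{-c|A|}.
\end{align}
\end{theorem}

By Jensen's inequality, Eq.~\eqref{eq:volume} shows that the mean second R\'enyi entropy, and hence the mean von Neumann entropy, is at least $2c|A|$.

We prove both theorems in Sec.~\ref{sec:contour}, after deriving their consequences. In those derivations $L$ is large, and we decrease $\epsilon_0$ and $c$ when necessary.

\section{Protection of quantum information}

\subsection{Logical States and Coherent Information}

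Let $G=\mathbb{Z}_N$ and let the measurements commute with the symmetry. The logical states of Ref.~\cite{VL} are
\begin{align}
|\psi(Q)\rangle=N^{-\frac{L-1}{2}}\sum_{j_1+\dots+j_L=Q}|j_1\cdots j_L\rangle\otimes|\xi\rangle,
\end{align}
where $Q\in\mathbb{Z}_N$ and $|\xi\rangle$ is any fixed state of the multiplicity spaces. We maximally entangle their span with a reference. Different charges remain orthogonal, so the final conditional state is pure with Schmidt weights
\begin{align}
P(Q|\bs)=\frac{p(\bs|Q)}{\sum_{Q'}p(\bs|Q')}.
\end{align}
The coherent information $I^{(c)}$, with the record retained, is the Born average of their Shannon entropy $H$.

A shift of the charge on any single site maps $|\psi(Q)\rangle$ to $|\psi(Q+1)\rangle$. These states therefore agree on every proper subset of the chain. Apply Theorem~\ref{thm:main} with $\theta=1/2$ to the difference between one logical state and their uniform mixture. The last term of Eq.~\eqref{eq:main} vanishes, and averaging over $Q$ gives
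\begin{align}\label{eq:posterior}
\overline{\lAngle\,\textstyle\sum_Q|P(Q|\bs)-1/N|\,\rAngle}\leq2e^{-cL}.
\end{align}
Since $\log N-H\leq N\sum_Q(P(Q|\bs)-1/N)^2$, we obtain
\begin{align}\label{eq:coherent}
\overline{I^{(c)}}\geq\log N-2Ne^{-cL}\qquad(t\leq e^{cL}).
\end{align}
This holds for every $N\geq2$ and every $n\geq1$.

\subsection{Non-Abelian Charges}

For general $G$, let $\rho_j$ be the maximally mixed state with total charge $j$. It is proportional to $\sum_g\chi_j(g)^*V(g)^{\otimes L}$, where $\chi_j$ is the character. The representation $V$ is faithful and contains the trivial irrep, so
\begin{align}
\zeta=\max_{g\neq1}|\Tr V(g)|/q<1.
\end{align}
This number is independent of $n$. Only the term $g=1$ survives a large partial trace, and hence
\begin{align}
\|\Tr_{A^c}(\rho_j-\rho_{j'})\|_1=\mathcal{O}(\zeta^{L-|A|}).
\end{align}
Choosing $\theta$ with $e^\theta\zeta^{1-\theta}<1$ in Theorem~\ref{thm:main} gives
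\begin{align}
\Delta_t(\rho_j-\rho_{j'})\leq e^{-cL}\qquad(t\leq e^{cL}).
\end{align}
Every nontrivial finite group thus has an exponentially fuzzy phase.

\subsection{Purification}

Let $\psi,\phi$ be independent vectors of standard complex Gaussians. Every matrix $X$ satisfies
\begin{align}\label{eq:gauss}
\E|\langle\phi|X|\psi\rangle|=\tfrac{\sqrt\pi}{2}\,\E\|X\psi\|\geq\tfrac\pi4\|X\|_2.
\end{align}
The last step is Jensen's inequality for the moduli of the components of $\psi$ in the singular basis of $X$.

Start the chain in the maximally mixed state. Let $K_\bs$ be the Kraus operator of a whole trajectory and $\rho_\bs$ its final state. Then $p(\bs)(\Tr\rho_\bs^2)^{1/2}=q^{-L}\|K_\bs^\dagger K_\bs\|_2$. With $O=q^{-L}|\psi\rangle\langle\phi|$, Eq.~\eqref{eq:gauss} gives
\begin{align}
\overline{\lAngle(\Tr\rho_\bs^2)^{1/2}\rAngle}\leq\tfrac4\pi\,\E\,\Delta_t(O).
\end{align}
Here $\E\|O\|_1\leq1$. Also $\E\|\Tr_{A^c}O\|_2^2=q^{|A|-L}$, so $\E\|\Tr_{A^c}O\|_1\leq q^{|A|-L/2}$.

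Take $\theta=1/25$ and bound the maximum in Eq.~\eqref{eq:main} by a sum over at most $e^{0.17L}$ sets. Since $q\geq2$, the last term has mean at most $e^{-L/10}$. We conclude that
\begin{align}
\overline{\lAngle(\Tr\rho_\bs^2)^{1/2}\rAngle}\leq e^{-cL}\qquad(t\leq e^{cL}).
\end{align}
The chain therefore keeps an extensive entanglement with a purifying reference for exponential time.

\subsection{Unrecorded Noise}

It is essential that the outcomes are retained. Take $G=\mathbb{Z}_N$ and replace each measurement by the dephasing channel $\rho\mapsto(1-p)\rho+p\sum_j\Pi_j\rho\Pi_j$.

For $Q\neq Q'$, the evolved operator $|\psi(Q)\rangle\langle\psi(Q')|$ only connects charge strings that differ on some site. Each noise layer thus multiplies its Hilbert--Schmidt norm by at most $1-p$, and the gates preserve this norm. Its trace norm after $t$ steps is at most $q^{L/2}(1-p)^t$. Without these off-diagonal terms the coherent information is zero. By continuity~\cite{AF}, it tends to zero once $t\geq p^{-1}L\log q$.

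The surface code tolerates weak dephasing for exponential $t$~\cite{DKLP}. For unrecorded noise, the equality in Ref.~\cite{VL} therefore depends on taking $n\to\infty$ first.

\section{$\mathbb{Z}_N$ Charge Sharpening Transition}

We now specialize to the clock measurement~\eqref{eq:clock}. Prepare $|\psi(Q)\rangle$ with $Q$ uniformly random. We define $t_\#$ as the first time at which $Q$ can be inferred from the gates and outcomes with mean error at most $1/4$.

\subsection{Fuzzy Phase}

For sufficiently large $T$, Eq.~\eqref{eq:posterior} limits the success probability to $1/N+2e^{-cL}$. Hence $t_\#>e^{cL}$.

There is also an exponential upper bound. The sum of the outcomes in one layer equals $Q$ plus $L$ independent noise variables, whatever the state within the sector. With $\omega=e^{2\pi i/N}$, the quantities $\omega^{\sum_xs_x}$ in successive layers are independent and have mean $\omega^Q\hat p^L$, where $\hat p=\sum_kp_k\cos(2\pi k/N)>0$. Chebyshev's inequality gives $t_\#=\mathcal{O}(\hat p^{-2L})$. Thus $t_\#=e^{\Theta(L)}$.

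\subsection{Comparison with the Gauge Theory}

An averaged gate reads the total charge of its two sites and prepares the maximally mixed state with that charge. If the gates are forgotten, the charges $k_l$ on the measured links thus form a uniformly random conserved flow of flux $Q$. The analogous fact for $U(1)$ was used in Ref.~\cite{Barratt}. At every $n$ we have
\begin{align}
\overline{p(\bs|Q)}\propto\sum_{\mathbf{k}:\,\text{flux }Q}\ \prod_lp_{k_l-s_l},
\end{align}
which is the record distribution of the surface code in Ref.~\cite{VL}.

Revealing the gates cannot increase the conditional entropy of $Q$. Hence $\overline{I^{(c)}}\leq I^{(c)}_{\rm bulk}\leq\log N$ for all parameters. In the weak-measurement regime, Eq.~\eqref{eq:coherent} then gives
\begin{align}
0\leq I^{(c)}_{\rm bulk}-\overline{I^{(c)}}\leq2Ne^{-cL}\qquad(t\leq e^{cL}).
\end{align}
In this regime the bulk-boundary equality holds at every multiplicity, up to an exponentially small error.

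\subsection{Sharp Phase}

For completeness, we apply the standard argument of Ref.~\cite{DKLP} to strong measurements. Let $\beta=\max_{j\neq j'}\sum_s\sqrt{p_{j-s}p_{j'-s}}$, which tends to zero with $T$. Ignore the gates and find the most likely conserved flow.

If its flux is wrong, its difference from the true flow $\mathbf k$ has a connected component $\mathbf f$ of nonzero flux. This component occupies $m\geq t$ links, and $\mathbf k+\mathbf f$ is at least as likely as $\mathbf k$. For a given $\mathbf f$, the latter event has probability at most $\beta^m$. Each link has at most six neighbors, so there are at most $L(36N)^m$ choices of $\mathbf f$. For $\beta\leq1/(72N)$ the error is at most $2L2^{-t}$, and $t_\#=\mathcal{O}(\log L)$.

Both the fuzzy and the sharp phase therefore exist for every $N\geq2$ and $n\geq1$.

\section{Contour Expansion}\label{sec:contour}

\subsection{Probes and Patches}

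Let $\cD_I$ be the channel that replaces a block of sites $I$ by the maximally mixed state. We call $\cD^0_I=\cD_I$ and $\cD^1_I=\id-\cD_I$ \emph{probes}, of spin $0$ and $1$. Inserting a probe and summing over its spin leaves a circuit unchanged.

For a circuit with probes and a density matrix as input, we define its \emph{weight} as the gate average of $\sum_\bs|\Tr(\text{output})|$. A final measurement of the output may be included in the record.

A \emph{patch} is a set of gates, measurements and probes that each site enters and leaves at most once. Fix its gates and outcomes, and divide each $\cM_s$ in it by $\pi_s$. Its operations compose to a linear map $\Psi$ on a system of some dimension $D$. We use the Choi operator
\begin{align}
\Ch(\Psi)=D\sum_{i,j}|i\rangle\langle j|\otimes\Psi(|i\rangle\langle j|),
\end{align}
which equals $\mathbb{I}$ for the completely depolarizing channel. With $Y=\Ch(\Psi)$, the \emph{activity} of the patch is
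\begin{align}
\nu=\|\E\,Y\otimes Y\|^{1/2}.
\end{align}
The norm is the operator norm. The average is over the gates and over independent outcomes with law $\pi$.

\begin{lemma}\label{lem:patch}
A circuit containing disjoint patches of activities $\nu_i$, and $m$ probes of spin $1$ outside them, has weight at most $2^m\prod_i\nu_i$.
\end{lemma}

\pf Each outside probe of spin $1$ is a difference of two channels, so it suffices to treat $m=0$. Fix the outside gates and let $y$ denote the outside outcomes. The trace of the output is linear in each patch. Up to the factors $\pi_s$, it has the form $\Tr[\Omega_y\bigotimes_iY_i]$.

The operator $\Omega_y$ is positive. Indeed, expanding the outside operations in Kraus operators writes this functional as a sum of squared moduli of linear amplitudes. Moreover $\sum_y\Tr\Omega_y=1$, because setting every $Y_i=\mathbb{I}$ gives a physical circuit in which the patches are replaced by single-site depolarizers.

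Each $Y_i$ is Hermitian, and different patches are independent. The Cauchy--Schwarz inequality gives
\begin{align}
\E\Big|\Tr\Big[\Omega_y\bigotimes_iY_i\Big]\Big|
&\leq\Big(\Tr\Big[\Omega_y^{\otimes2}\bigotimes_i\E\,Y_i^{\otimes2}\Big]\Big)^{1/2}\nonumber\\
&\leq\Tr\Omega_y\prod_i\nu_i .
\end{align}
The factors $\pi_s$ turn the sum over patch outcomes into $\E$. Summing over $y$ completes the proof. \epf

The outside circuit enters only through positivity and normalization. For this reason no factor exponential in the spacetime volume appears.

\subsection{Defects}

Let $\ell$ be a large multiple of $16$. Divide the ring into $M$ blocks with lengths in $[\ell,2\ell)$, and choose $K+1$ time slices, or \emph{rows}, spaced by $\ell$ steps. Probes may be inserted on any block of any row. Their spins $\sigma_{i,k}$ live on the grid $\mathbb{Z}_M\times\{0,\dots,K\}$. We use two kinds of defect.

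A \emph{horizontal defect} is a pair of adjacent probes in one row with opposite spins. Let $J$ be the union of their blocks, and let $\Lambda$ be $J$ together with one more block on each side. For a bond $x$ in $\Lambda$, let $d(x)$ be the smaller of the numbers of sites of $\Lambda$ on its two sides, and put
\begin{align}\label{eq:height}
h(x)=\min\{\lceil d(x)/2\rceil,\ \ell/4\}.
\end{align}
The patch contains the gates on each bond $x$ in the first $h(x)$ layers above and below the row. It also contains any probes present on $\Lambda$ in that row, and the measurements between these operations.

A \emph{vertical defect} consists of three adjacent probes of spin $0$ and a probe of spin $1$ directly above or below the middle one. Its patch contains the four probes, the gates between the two rows in the light cone of the spin-$1$ block, and the measurements between these operations. The light cone fits within the three blocks.

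\begin{lemma}\label{lem:defect}
For every $G$, $\eta>0$ and $\ell_0$ there are $\epsilon_0>0$ and $\ell_1$ with the following property. For each allowed $n$, some $\ell\in[\ell_0,\ell_1]$ makes the activity of every defect at most $\eta$ whenever $\epsilon\leq\epsilon_0$.
\end{lemma}

The proof occupies Appendices~\ref{app:gap}--\ref{app:uniform}. It treats $\epsilon=0$ first and then uses continuity on a patch of fixed size.

\subsection{Summing over Contours}

Call an edge of the grid \emph{broken} if its two spins differ. Two edges are adjacent if they border a common plaquette. A \emph{contour} is a connected component of the broken edges.

We assign a defect to every broken edge. A horizontal edge is itself a horizontal defect. For a vertical edge, inspect the two horizontal neighbors of its spin-$0$ end. Either one of them has spin $1$, giving a horizontal defect, or there is a vertical defect.

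Each patch lies within a bounded grid distance of its edge. There is therefore an absolute constant $Z_0$ such that the patches of any $E$ edges include at least $E/Z_0$ disjoint ones.

Row $0$ will be pinned to a fixed pattern at a temporal boundary, where a horizontal patch does not fit. We call a broken edge \emph{idle} if its defect is a horizontal one in row $0$, and \emph{live} otherwise. Given the pinned pattern, this label depends only on the edge. In particular, a vertical edge in column $i$ is live if $\sigma_{i,0}=1$, or if $\sigma_{i-1,0}=\sigma_{i+1,0}=0$.

\begin{lemma}\label{lem:peierls}
Pin row $0$ to a pattern with $m_0$ ones. Either pin row $K$ to zeros, or assume that the circuit extends $\ell$ steps beyond it. Declare some connected edge sets \emph{relevant}. Suppose that in every configuration the relevant contours together have at least $k_1>0$ live edges and at most $k_0$ idle edges.

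If all defects have activity at most $\eta$, and
\begin{align}
\lambda=2^{13}\eta^{k_1/[Z_0(k_0+k_1)]}\leq1,
\end{align}
then the circuit with only the pinned probes has weight at most
\begin{align}\label{eq:peierls}
2^{m_0}\lambda^{k_1/2}\exp\sum_{\gamma\ \mathrm{relevant}}\lambda^{|\gamma|/2}.
\end{align}
\end{lemma}

\pf Insert all remaining probes and sum over their spins. Let $\cC(\sigma)$ be the family of relevant contours. For a family $\cC$, set $F(\cC)=1$ if it has at least $k_1$ live edges, and $F(\cC)=0$ otherwise. M\"obius inversion gives
\begin{align}\label{eq:mobius}
1&=F(\cC(\sigma))=\sum_{\cC\subseteq\cC(\sigma)}\hat F(\cC),\\
\hat F(\cC)&=\sum_{\cC'\subseteq\cC}(-1)^{|\cC\setminus\cC'|}F(\cC').\nonumber
\end{align}
Since $F$ is increasing, $|\hat F(\cC)|\leq2^{|\cC|}F(\cC)$.

Insert Eq.~\eqref{eq:mobius} into the spin sum, and fix a contributing family $\cC$ with $E$ edges. The condition $\cC\subseteq\cC(\sigma)$ involves only the corners of plaquettes bordering these edges. There are at most $6E$ such spins. All other unpinned spins can be summed freely, which removes their probes.

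At most $2^{6E}$ circuits remain. Each has at most $6E+m_0$ probes of spin $1$, and at least $Ek_1/(k_0+k_1)$ of the edges of $\cC$ are live. By Lemma~\ref{lem:patch}, the family contributes at most $2^{m_0}\lambda^E$, including the factor $|\hat F|\leq2^E$. Finally, $E\geq k_1$ gives $\lambda^E\leq\lambda^{k_1/2}\lambda^{E/2}$. Summing over families and using $1+x\leq e^x$ yields Eq.~\eqref{eq:peierls}. \epf

We need two elementary facts about contours. First, every edge has at most six neighbors, so at most $36^m$ connected sets of $m$ edges contain a given edge. We will take $36\sqrt\lambda\leq1/4$.

Second, let $\gamma$ be a union of contours, and let $z_i(\gamma)$ be the parity of its number of vertical edges in column $i$. Every plaquette has an even number of edges in $\gamma$. Summing over the plaquettes between two columns gives
\begin{align}\label{eq:parity}
z_i(\gamma)+z_{i+1}(\gamma)=b_i^0(\gamma)+b_i^K(\gamma)\pmod2.
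\end{align}
Here $b_i^k(\gamma)=1$ if $\gamma$ contains the horizontal edge between these columns in row $k$, and it is zero otherwise.

\subsection{Proof of Theorem~\ref{thm:main}}

Take $\ell_0\geq2/\theta$ and $M=\lfloor L/\ell\rfloor$. Since $\Delta_t$ is nondecreasing, we may prolong the circuit to time $K\ell$, with $K=\lceil t/\ell\rceil$. Put row $0$ at the initial time. Pin row $K$ to zeros, which has no effect because the output is traced. Expand $O$ over the spin patterns of row $0$.

Consider first a pattern with $m_0<\theta M/2$ ones. The blocks carrying them form a set $A$ with $|A|\leq\theta L$. The corresponding component of $O$ has trace norm at most $2^{m_0}\|\Tr_{A^c}O\|_1$. The sum of $2^{m_0}$ over all patterns is $3^M\leq e^{\theta L}$. These patterns thus give the last term of Eq.~\eqref{eq:main}.

For any other pattern, call a connected edge set relevant if it contains a horizontal edge of row $0$ or has at least $M$ edges. For an irrelevant contour, Eq.~\eqref{eq:parity} shows that $z_i$ is constant. This constant is zero, since the contour has fewer than $M$ edges.

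A column with $\sigma_{i,0}=1$ has an odd number of broken vertical edges. It therefore contains one belonging to a relevant contour, and that edge is live. We can apply Lemma~\ref{lem:peierls} with $k_1=\theta M/2$ and $k_0=2M$. For $K\leq2^M$ and $M\geq3$,
\begin{align}
\sum_{\gamma\ \mathrm{relevant}}\lambda^{|\gamma|/2}\leq\frac M3+\frac83M(K+1)4^{-M}\leq M.
\end{align}
The operator $O$ is a combination of density matrices whose coefficients have total modulus at most $2\|O\|_1$. The remaining patterns thus contribute at most
\begin{align}
2\|O\|_1\,3^Me^M\lambda^{\theta M/4}.
\end{align}
The ratio $k_1/(k_0+k_1)$ depends only on $\theta$. We may choose $\eta$, in terms of $\theta$ alone, so that this bound is at most $e^{-M}\|O\|_1$. Lemma~\ref{lem:defect} then supplies $\epsilon_0$ and $\ell_1$. With $c=1/(4\ell_1)$, we have $e^{-M}\leq e^{-cL}$, and $t\leq e^{cL}$ ensures $K\leq2^M$. \epf

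\subsection{Proof of Theorem~\ref{thm:volume}}

Divide $A$ into $m=\lfloor|A|/\ell\rfloor\geq4$ blocks and $A^c$ into at least $m$ blocks. Put row $k$ at time $t-k\ell$, for $0\leq k\leq K=m-1$. Row $0$ is now at the final time, and row $K$ is at least $\ell$ steps from the initial time. Pin row $0$ to zeros on $A^c$.

Expand $p(\bs)\rho_{A|\bs}$ over the patterns of row $0$ on $A$. By the triangle inequality, it suffices to bound the Hilbert--Schmidt norm of each component $X_\bs$, summed over $\bs$ and averaged over gates.

If at least $m/2$ of these spins are zero, then $\|X_\bs\|_2\leq p(\bs)q^{-\ell m/4}$. Such patterns contribute at most $2^{m-\ell m/4}\leq2^{-3m}$ in total.

For the other patterns, Eq.~\eqref{eq:gauss} and polarization give
\begin{align}
\|X_\bs\|_2\leq\tfrac8\pi\,\E|\langle\psi|X_\bs|\psi\rangle|.
\end{align}
Because $\E|\psi\rangle\langle\psi|=\mathbb{I}$, the Gaussian vectors define a measurement on $A$. After summing over $\bs$ and averaging over gates, the right side is $8/\pi$ times a weight to which Lemma~\ref{lem:peierls} applies.

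Call a connected edge set relevant if it contains one of the at most $m+1$ broken horizontal edges of row $0$. There are at most $2m+3\leq3m$ idle edges. We claim that the union $\gamma$ of the relevant contours has at least $m/2$ live edges.

If $\gamma$ contains a horizontal edge of row $K$, connectivity forces it to contain one in each of the rows $1,\dots,K$. These edges are live, which proves the claim in this case. Otherwise, Eq.~\eqref{eq:parity} shows that $z_i(\gamma)+\sigma_{i,0}$ is constant modulo two. If the constant is zero, each of the more than $m/2$ columns with $\sigma_{i,0}=1$ contains a live edge of $\gamma$. If it is one, the same holds for the columns of $A^c$ that are not adjacent to $A$, and there are at least $m-2$ of them.

We can therefore take $k_1=m/2$ and $k_0=3m$. The sum in Eq.~\eqref{eq:peierls} is at most $(m+1)/3\leq m$. The left side of Eq.~\eqref{eq:volume} is thus at most
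\begin{align}
2^{-3m}+\tfrac8\pi\,3^me^m\lambda^{m/4}.
\end{align}
For a sufficiently small absolute constant $\eta$, this is at most $e^{-m}$. Since $m\geq|A|/(2\ell_1)$, the theorem follows. \epf

\section{Discussion}

We have shown that weakly monitored circuits with a finite symmetry group store quantum information for exponential time at fixed local dimension. For $\mathbb{Z}_N$, this removes the large-multiplicity limit from the fuzzy phase of Ref.~\cite{VL}. The same argument covers non-Abelian groups and gives extensive entropy and volume-law entanglement. It uses only the first two moments of the gates. With trivial $G$, it therefore also applies to random two-qubit Clifford gates.

The threshold $\epsilon_0$ obtained here is positive but not quantitative, and the argument does not locate the transition. We have also not proved the existence of the intermediate Coulomb phase for $N>4$. The inequality $\overline{I^{(c)}}\leq I^{(c)}_{\rm bulk}$ shows that finite multiplicity can only speed up sharpening. A linear lower bound on $t_\#$ in that phase would require a different method, as would continuous symmetry groups, for which the gap of Appendix~\ref{app:gap} is absent.

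\appendix

\section{Two-replica ground space and gap}\label{app:gap}

Fix $G$ and $n$. We give operators on two replicas the inner product $\Tr(A^\dagger B)/\dim$. Let $\cG=G\wr S_2$, the enlarged symmetry familiar from Ref.~\cite{BCA2}. Each $a\in\cG$ defines a unit vector $|a\rangle$ on one site. It is the unitary $V(g_1)\otimes V(g_2)$, possibly multiplied by the replica swap. For an interval $J$, let $P_J$ be the orthogonal projector onto the span of the vectors $|a\rangle^{\otimes J}$.

The two-replica average of a gate is $P_{\{x,x+1\}}$. Indeed, this average projects onto the commutant of the operators $U\otimes U$. By polarization, those operators span the commutant of $\cG$, and the double commutant theorem applies. Each gate projector is also unital and completely positive.

\subsection{Ground Space}

For $n\geq2$ the vectors $|a\rangle$ are linearly independent. This is because the $V(g)$ are independent, as are the identity and swap on the multiplicity spaces.

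For Abelian $G$ and $n=1$, group the vectors into classes according to the product $g_1g_2$. Different classes are orthogonal. Each class consists of $|G|$ orthonormal unswapped vectors and $|G|$ orthonormal swapped vectors, with all cross overlaps equal to $1/|G|$. The only linear relation in a class equates the sums of the two types. Each class thus spans $2|G|-1\geq3$ dimensions.

In both cases $\mu=\max_{a\neq a'}|\langle a|a'\rangle|<1$. The Gram matrix of the $|a\rangle^{\otimes J}$ is $\mathbb{I}+\mathcal{O}(\mu^{|J|})$, so in operator norm
\begin{align}\label{eq:PJ}
P_J=\sum_a\big(|a\rangle\langle a|\big)^{\otimes J}+\mathcal{O}(\mu^{|J|}).
\end{align}

We claim that the common fixed space of the gate projectors in $J$ is the range of $P_J$. Assume this for $m\geq2$ sites. A fixed vector on $m+1$ sites can then be written in two ways,
\begin{align}
\sum_a|a\rangle^{\otimes m}|u_a\rangle=\sum_a|v_a\rangle|a\rangle|a\rangle.
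\end{align}
Separating site $m$ gives $\sum_a|a\rangle\otimes M_a=0$, where
\begin{align}
M_a=|a\rangle^{\otimes(m-1)}\otimes|u_a\rangle-|v_a\rangle\otimes|a\rangle.
\end{align}
It suffices to show that every $M_a$ vanishes, since then $|u_a\rangle\propto|a\rangle$. For $n\geq2$ this follows from independence.

For $n=1$, all $M_a$ in a class equal one tensor $M_0$ up to sign. Its Schmidt rank is at most two. If the rank were two, its right support would contain every $|a\rangle$ in the class, which is impossible in two dimensions. If $M_0=|x\rangle\otimes|y\rangle\neq0$, each $a$ would satisfy $|x\rangle\propto|a\rangle^{\otimes(m-1)}$ or $|y\rangle\propto|a\rangle$. This allows at most two elements, whereas a class has at least four. Hence $M_0=0$.

\subsection{Spectral Gap}

The Hamiltonians $H_J=\sum_x(1-P_{\{x,x+1\}})$ have a gap $\Delta>0$ that is uniform in $J$. We recall the standard argument~\cite{FNW,Nachtergaele}.

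Divide a long interval into cells $B_i$ with lengths between $w$ and $2w$, and put $h_i=1-P_{B_i\cup B_{i+1}}$. For large $w$, Eq.~\eqref{eq:PJ} shows that the product of two neighboring ground projectors is within $1/4$ of the projector onto their intersection. Lemma~6.3 of Ref.~\cite{FNW} then gives
\begin{align}
h_ih_{i+1}+h_{i+1}h_i\geq-\tfrac14(h_i+h_{i+1}).
\end{align}
All other pairs commute, so $(\sum_ih_i)^2\geq\frac12\sum_ih_i$. Finally, $H_J\geq\frac12\Delta_w\sum_ih_i$, where $\Delta_w>0$ is the smallest gap on at most $4w$ sites. The two sides have the same kernel, which proves the claim.

A \emph{sweep} $S_J$ is a product of all gate projectors in $J$, each appearing once, in any order. The detectability lemma~\cite{AALV,AAV} applies to frustration-free sums of projectors in which each term fails to commute with at most $g$ others. It bounds such a product by $(1+\Delta/g^2)^{-1/2}$ on the complement of the ground space. Here $g=2$, so
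\begin{align}\label{eq:sweep}
\|S_J(1-P_J)\|\leq\kappa=(1+\Delta/4)^{-1/2}<1.
\end{align}

\section{Defects without measurements}\label{app:defect}

Set $\epsilon=0$. A vertical defect then vanishes identically. If $\Lambda$ is the union of its three blocks and $I$ is the middle one, any unitary channel $\mathcal{U}$ on $\Lambda$ satisfies
\begin{align}
\cD^1_I\,\mathcal{U}\,\cD_\Lambda=\cD_\Lambda\,\mathcal{U}\,\cD^1_I=0.
\end{align}

We show that the activity of a horizontal defect tends to zero as $\ell\to\infty$, at fixed $G$ and $n$. Its square is
\begin{align}
\nu^2=\|\Ch(\Phi_+\cF\Phi_-)\|.
\end{align}
Here $\Phi_\pm$ are the products of gate projectors above and below the row. The operator $\cF$ is the product of the doubled probes, and it is an orthogonal projector. The maps $\Phi_+$ and $\Phi_-^\dagger$ have the same form.

The gap will give an exponentially small norm on the two-replica Hilbert space. We must convert this into a bound on the Choi operator, at an exponential cost with an arbitrarily small rate. The conversion is related to anticoncentration~\cite{DHB}. Our derivation follows the pattern of Nash's smoothing argument~\cite{Nash}.

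\subsection{An Auxiliary Norm}

For a map on two-replica operators, define
\begin{align}
\|\Psi\|_\star=\|\Ch(\Psi\Psi^\dagger)\|^{1/2}.
\end{align}
We write $\|\Psi\|$ for its norm as an operator on the two-replica Hilbert space. If $\{e_\alpha\}$ is an orthonormal basis, then
\begin{align}
\Ch(\Psi_1\Psi_2^\dagger)=\sum_\alpha\Psi_2(e_\alpha)^*\otimes\Psi_1(e_\alpha),
\end{align}
where the asterisk denotes entrywise conjugation. Haagerup's inequality~\cite{Haagerup} states that
\begin{align}
\Big\|\sum_\alpha B_\alpha^*\otimes A_\alpha\Big\|^2\leq\Big\|\sum_\alpha A_\alpha^*\otimes A_\alpha\Big\|\,\Big\|\sum_\alpha B_\alpha^*\otimes B_\alpha\Big\|.\nonumber
\end{align}
It follows that
\begin{align}\label{eq:CS}
\|\Ch(\Psi_1\Psi_2^\dagger)\|\leq\|\Psi_1\|_\star\|\Psi_2\|_\star,
\end{align}
and hence that $\|\cdot\|_\star$ obeys the triangle inequality. It is multiplicative under tensor products, and it equals $q^2$ for the identity map on one site.

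If $\mathcal{E}$ is unital and completely positive, and $C$ is any linear map, then
\begin{align}\label{eq:ideal}
\|\mathcal{E}\Psi C\|_\star\leq\|\Psi\|_\star\|C\|.
\end{align}
To see this, note that $\mathcal{E}$ acts on both factors of the Choi operator by unital completely positive maps, which contract its norm. A unitary $C$ leaves $\Psi\Psi^\dagger$ unchanged, and every contraction is an average of two unitaries.

Finally, expand $P_B$ using the inverse Gram matrix. Since each $a$ is a unitary operator, $\|\Ch(P_B)\|$ is at most the sum of the moduli of the entries of that matrix. For a sufficiently long interval $B$ we thus have
\begin{align}\label{eq:cell}
\|P_B\|_\star^2\leq2|\cG|,\qquad\|1-P_B\|_\star\leq q^{2|B|}.
\end{align}

\subsection{The Outer Layers}

Fix a large integer $b$ and choose $r$ such that $q^2\kappa^{r/b^2}\leq1$. We take $\ell\geq16r$, and later let $\ell\to\infty$ with $b$ and $r$ fixed.

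Number the layers above the row by $u\geq1$. For $0\leq j<r$, let $S_j$ be the time-ordered product of the gate projectors with
\begin{align}
h(x)-2j-2<u\leq h(x)-2j.
\end{align}
Since $h$ changes by at most one between bonds, these sets respect the causal order. We can write
\begin{align}
\Phi_+=S_0S_1\cdots S_{r-1}\Phi_{\rm core},
\end{align}
where $\Phi_{\rm core}$ contains the gates with $u\leq h(x)-2r$.

Each $S_j$ has exactly one gate on every bond with $d(x)\geq4r$. The layer of this gate changes by $\pm1$ from one bond to the next. A monotone run of $m$ steps must satisfy $m\leq\lceil m/2\rceil+1$, by Eq.~\eqref{eq:height}, so $m\leq3$. Away from the ends, any six consecutive bonds therefore contain a local maximum of the layer.

Select local maxima with spacings between $b$ and $2b$. Their gates can be applied last within $S_j$. Removing them leaves a tensor product of sweeps on cells $B$, together with contractions on two end cells. The lengths of the end cells are bounded in terms of $b$ and $r$.

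Call a cell $B$ excited on the range of $1-P_B$. Let $P_j^{\rm lo}$ project onto the states with at most $|\Lambda|/b^2$ excited cells, acting as the identity on the end cells. Put $P_j^{\rm hi}=1-P_j^{\rm lo}$. Each sweep commutes with its $P_B$, so Eq.~\eqref{eq:sweep} gives
\begin{align}\label{eq:hi}
\|S_jP_j^{\rm hi}\|\leq\kappa^{|\Lambda|/b^2}.
\end{align}
There are at most $|\Lambda|/b$ cells, and the excited cells in any term of $P_j^{\rm lo}$ contain at most $2|\Lambda|/b$ sites. Summing Eq.~\eqref{eq:cell} over the sets of excited cells gives
\begin{align}\label{eq:lo}
\|P_j^{\rm lo}\|_\star\leq C_{b,r}\,e^{C_1|\Lambda|/b}.
\end{align}
The constant $C_1=\log(2q^4\sqrt{2|\cG|})$ is independent of $b$.

Now use the telescoping identity
\begin{align}
S_0\cdots S_{r-1}={}&\sum_{j=0}^{r-1}S_0\cdots S_jP_j^{\rm lo}\prod_{i>j}(S_iP_i^{\rm hi})\nonumber\\
&+\prod_{i=0}^{r-1}(S_iP_i^{\rm hi}),
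\end{align}
with indices increasing from left to right. Equations~\eqref{eq:ideal} and~\eqref{eq:lo} bound each term of the sum. By Eq.~\eqref{eq:hi}, the last term has $\star$-norm at most $q^{2|\Lambda|}\kappa^{r|\Lambda|/b^2}\leq1$. Since $|\Lambda|<8\ell$, we obtain
\begin{align}\label{eq:cap}
\|S_0\cdots S_{r-1}\|_\star\leq C'_{b,r}\,e^{8C_1\ell/b}.
\end{align}
By Eq.~\eqref{eq:ideal}, a bound of the same form holds for $\|\Phi_-^\dagger\|_\star$.

\subsection{The Core}

Let $\cF_J$ be the two doubled probes that define the defect. The core contains the full future light cone of $J$ for $\ell/8$ layers. The other gates in these layers can be applied before those of the cone, and they commute with $\cF_J$. Since all gate projectors and probes are contractions,
\begin{align}
\|\Phi_{\rm core}\cF\|\leq\|\Phi_{\rm cone}\cF_J\|.
\end{align}

Each successive pair of layers in the cone is a sweep on an interval $J_i$, with $J\subseteq J_1\subseteq J_2\subseteq\cdots$. The projector $P_{J_i}$ absorbs $P_J$ and all earlier sweeps. A vector annihilated by $P_J$ is therefore annihilated by $P_{J_i}$ when it enters the $i$th sweep. Equation~\eqref{eq:sweep} gives
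\begin{align}
\|\Phi_{\rm cone}(1-P_J)\|\leq\kappa^{\ell/16}.
\end{align}

It remains to bound $\|P_J\cF_J\|=\|\cF_JP_J\|$. The spin-$1$ probe annihilates $|a\rangle^{\otimes J}$ when $a$ is the identity. For any other $a$, the doubled spin-$0$ probe reduces its norm to at most $\mu^\ell$. The Gram matrix is at least $\mathbb{I}/2$ for large $\ell$, so
\begin{align}\label{eq:core}
\|\Phi_{\rm core}\cF\|\leq\kappa^{\ell/16}+\sqrt{2|\cG|}\,\mu^\ell.
\end{align}

Combining Eqs.~\eqref{eq:CS}, \eqref{eq:ideal}, \eqref{eq:cap} and~\eqref{eq:core}, we find
\begin{align}\label{eq:activity}
\nu^2\leq C''_{b,r}\,e^{16C_1\ell/b}\big(\kappa^{\ell/16}+\mu^\ell\big).
\end{align}
None of $C_1$, $\kappa$ and $\mu$ depends on $b$. For sufficiently large $b$, the right side decays exponentially in $\ell$. The bound is uniform over the block lengths, the brickwork parity and the other probes in the patch.

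\section{Weak measurements and uniformity in the multiplicity}\label{app:uniform}

At fixed $\ell$ there are finitely many types of patch. In $\E\,Y\otimes Y$, each measurement is replaced by
\begin{align}
\cM^{(2)}=\sum_s\pi_s^{-1}\cM_s\otimes\cM_s.
\end{align}
Equation~\eqref{eq:strength} gives $\|\cM^{(2)}-\id\|_\diamond\leq2\epsilon+\epsilon^2$. Since $\cM^{(2)}$ is self-adjoint, the same bound holds for the action of this difference in operator norm. Continuity and Appendix~\ref{app:defect} already prove Lemma~\ref{lem:defect} for each fixed $n$. We now remove the dependence on $n$.

For $n\geq2$, write each gate projector as
\begin{align}
P_{\{x,x+1\}}=\sum_{a,a'}w_{aa'}|aa\rangle\langle a'a'|,
\end{align}
where $w$ is the inverse Gram matrix. Overlaps between swapped and unswapped vectors are $\mathcal{O}(1/n)$, while overlaps within each type are independent of $n$. Thus $w$ is uniformly bounded and converges to a block-diagonal matrix.

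Expand all gates in this way, and expand all probes into products of single-site depolarizers and identities. The number of terms is independent of $n$. Each internal wire gives a scalar $\langle a|\mathcal{E}|a'\rangle$, and each external leg gives an operator $\mathcal{E}(a)$ or its conjugate. Here $\mathcal{E}$ is a composition of depolarizers and $\cM^{(2)}$.

Every site of a horizontal patch meets a gate, since $h\geq1$. A site of a vertical patch that meets no gate is completely depolarized and contributes $\mathbb{I}$. All factors are therefore bounded uniformly in $n$. For $\epsilon\leq1$ we obtain
\begin{align}\label{eq:cont}
|\nu(\epsilon)^2-\nu(0)^2|\leq C(G,\ell)\,\epsilon.
\end{align}

Next set $\epsilon=0$ and let $n\to\infty$ in a fixed horizontal patch. Its gates form a connected network. A term that mixes swapped and unswapped labels is $\mathcal{O}(1/n)$. So is a term with only swapped labels, because depolarizing either replica of a swapped element reduces its operator norm to at most $1/q$.

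The unswapped terms, with the limiting coefficients $w$, sum to $\E Y\otimes\E Y$. The operator $\E Y$ is a combination of tensor products of the $V(g)$ with coefficients independent of $n$. Its norm is therefore independent of $n$. For any unit vector $v$ we have $\langle v|\E Y|v\rangle^2\leq\E\langle v|Y|v\rangle^2\leq\nu^2$. Applying this at $n=2$ gives
\begin{align}
\lim_{n\to\infty}\nu_n=\|\E Y\|\leq\nu_{n=2}.
\end{align}

By Eq.~\eqref{eq:activity}, we can choose $\ell\geq\ell_0$ so that all activities at $n=2$ are at most $\eta/4$. For the same $\ell$, they are at most $\eta/2$ for all $n$ beyond some $n_0$. Equation~\eqref{eq:cont} gives one value of $\epsilon_0$ for all these $n$. The finitely many remaining multiplicities are covered by the fixed-$n$ result. Taking the largest $\ell$ and the smallest $\epsilon_0$ proves Lemma~\ref{lem:defect}. \epf

\begin{thebibliography}{99}
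\bibitem{LCF} Y. Li, X. Chen, and M. P. A. Fisher, Phys. Rev. B \textbf{98}, 205136 (2018).
\bibitem{SRN} B. Skinner, J. Ruhman, and A. Nahum, Phys. Rev. X \textbf{9}, 031009 (2019).
\bibitem{GH} M. J. Gullans and D. A. Huse, Phys. Rev. X \textbf{10}, 041020 (2020).
\bibitem{CBQA} S. Choi, Y. Bao, X.-L. Qi, and E. Altman, Phys. Rev. Lett. \textbf{125}, 030505 (2020).
\bibitem{Agrawal} U. Agrawal \emph{et al.}, Phys. Rev. X \textbf{12}, 041002 (2022).
\bibitem{Barratt} F. Barratt, U. Agrawal, A. C. Potter, S. Gopalakrishnan, and R. Vasseur, Phys. Rev. Lett. \textbf{129}, 200602 (2022).
\bibitem{Majidy} S. Majidy \emph{et al.}, arXiv:2305.13356.
\bibitem{MaVasseur} R. Ma and R. Vasseur, arXiv:2608.19325.
\bibitem{VL} A. Vijay and J. Y. Lee, \emph{Holographically emergent gauge theory in symmetric quantum circuits}, arXiv:2511.21685.
\bibitem{VL2} A. Vijay and J. Y. Lee, arXiv:2512.22121.
\bibitem{MT} R. Mukherjee and S. Trebst, arXiv:2607.18374.
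\bibitem{EH} H. Ebisu and M. Honda, arXiv:2611.06154.
\bibitem{BCA} Y. Bao, S. Choi, and E. Altman, Phys. Rev. B \textbf{101}, 104301 (2020).
\bibitem{JYVL} C.-M. Jian, Y.-Z. You, R. Vasseur, and A. W. W. Ludwig, Phys. Rev. B \textbf{101}, 104302 (2020).
\bibitem{Vasseur} R. Vasseur, arXiv:2602.17258.
\bibitem{FHH} L. Fidkowski, J. Haah, and M. B. Hastings, Quantum \textbf{5}, 382 (2021).
\bibitem{Magni} B. Magni, F. Gerbino, X. Turkeshi, and A. De Luca, arXiv:2607.06683.
\bibitem{Suzuki} R. Suzuki, J. Haferkamp, J. Eisert, and P. Faist, Quantum \textbf{9}, 1627 (2025).
\bibitem{MHM} M. McGinley, W. W. Ho, and D. Malz, Phys. Rev. X \textbf{15}, 021059 (2025).
\bibitem{AF} R. Alicki and M. Fannes, J. Phys. A \textbf{37}, L55 (2004).
\bibitem{DKLP} E. Dennis, A. Kitaev, A. Landahl, and J. Preskill, J. Math. Phys. \textbf{43}, 4452 (2002).
\bibitem{BCA2} Y. Bao, S. Choi, and E. Altman, Ann. Phys. \textbf{435}, 168618 (2021).
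\bibitem{FNW} M. Fannes, B. Nachtergaele, and R. F. Werner, Commun. Math. Phys. \textbf{144}, 443 (1992).
\bibitem{Nachtergaele} B. Nachtergaele, Commun. Math. Phys. \textbf{175}, 565 (1996).
\bibitem{AALV} D. Aharonov, I. Arad, Z. Landau, and U. Vazirani, in \emph{Proceedings of STOC 2009}, p.~417.
\bibitem{AAV} A. Anshu, I. Arad, and T. Vidick, Phys. Rev. B \textbf{93}, 205142 (2016).
\bibitem{DHB} A. M. Dalzell, N. Hunter-Jones, and F. G. S. L. Brand\~ao, PRX Quantum \textbf{3}, 010333 (2022).
\bibitem{Nash} J. Nash, Am. J. Math. \textbf{80}, 931 (1958).
\bibitem{Haagerup} U. Haagerup, \emph{Injectivity and decomposition of completely bounded maps}, Lecture Notes in Mathematics Vol.~1132 (Springer, 1985). See also G. Pisier, \emph{Introduction to Operator Space Theory} (Cambridge University Press, 2003), Chap.~7.
\end{thebibliography}

\end{document}
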